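\documentclass[aps,prb,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{Surface-hopping dynamics from bath averaging: an exact limit and a sharp decoherence threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Surface hopping presumes that an environment removes the coherence created at each nonadiabatic transition. Grunwald, Kim and Kapral gave numerical evidence that a thermal bath average often justifies this, while an average over the quantum dispersion alone sometimes does not. We settle both questions for their model in the semiclassical limit with Landau--Zener probabilities of order one. We start from exact quantum dynamics and make no Markovian approximation. After a quantum or classical bath average, observables converge to those of a Markovian hopping process, for any number of recrossings and arbitrarily weak friction. So does the quantum equilibrium correlation function that determines the reaction rate. A narrow Gaussian average suffices if and only if its width divided by $\hbar$ diverges. The quantum dispersion lies exactly on this threshold and fails at every fixed positive temperature. It only multiplies the weight of each coherence by $e^{-\beta E/6}$, where $E$ is the bath energy associated with the difference of the two interfering paths.
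\end{abstract}

\maketitle

\section{Introduction}

Charge transfer in solution and the relaxation of excited molecules involve too many degrees of freedom for a direct quantum calculation. They are usually simulated with classical trajectories that switch at random between potential surfaces.~\cite{TP,Tully} A passage through an avoided crossing, however, produces a superposition, and its components can interfere at a later passage. Theories of reactions with friction often assume that the environment makes successive passages independent.~\cite{FW,CW}

Grunwald and Kapral related this assumption to the decay of a bath averaged memory kernel in quantum-classical Liouville dynamics.~\cite{KC,GK} Grunwald, Kim and Kapral then examined the role of the initial bath distribution.~\cite{GKK} In their simulations the kernel decayed quickly for quantum and for classical sampling, but not when only the quantum dispersion was averaged. Their master equation rests on a Markovian approximation whose error is not controlled. Later reductions of quantum-classical dynamics to surface hopping also require such approximations,~\cite{RK,SOL,Kapral} which have been argued to fail near a crossing.~\cite{GN} Within the fewest-switches scheme, averaging over initial conditions does not generally reproduce decoherence.~\cite{SS}

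The rigorous results closest to ours concern isolated molecules. Hagedorn and Joye propagated wave packets through a small avoided crossing.~\cite{HJ} Fermanian Kammerer and Lasser justified Landau--Zener hopping for general initial states, assuming that trajectories reach the crossing only once.~\cite{FL} They note that the approximation breaks down when two branches arrive there together. Recombining branches are also the obstacle in ray-splitting problems.~\cite{JSS} The convergent hopping representation of Lu and Zhou retains the phases of the trajectories.~\cite{LZ}

Here we prove that a harmonic bath prevents recombination, so that no hypothesis on interference or on the number of crossings is needed. We then determine exactly how much bath averaging a hopping description requires. The argument uses the matching method of Hagedorn and Joye, with estimates independent of the size of the bath. It also uses Halliwell's observation that bath oscillators record the Fourier components of a trajectory.~\cite{Halliwell}

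Section~\ref{theory} splits an evolved observable into its surface-hopping value and a coherent remainder. Section~\ref{rate} treats the full bath average and the reaction rate. The threshold and its consequence for quantum dispersion are derived in Sec.~\ref{disp}, and Sec.~\ref{conc} describes the scope of the results.

\section{Theory}\label{theory}

In mass-weighted coordinates the Hamiltonian is
\begin{equation}
\hat H=\frac{\hat P_0^2}{2}+V(\hat R_0)+\gamma\hat R_0\sigma_z+\sqrt\hbar\,\delta\,\sigma_x
+\sum_j\Big[\frac{\hat P_j^2}{2}+\frac{\omega_j^2}{2}\Big(\hat R_j-\frac{c_j\hat R_0}{\omega_j^2}\Big)^2\Big].
\end{equation}
Here $\gamma,\delta>0$, and $V$ is a nonconstant polynomial of even degree with positive leading coefficient. A quartic double well gives the model of Ref.~\onlinecite{GKK}. We let $\hbar\to0$ with $V$, $\gamma$, $\delta$, the inverse temperature $\beta$ and the time $t>0$ fixed. The factor $\sqrt\hbar$ keeps the Landau--Zener probability of order one.

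The bath is finite for each $\hbar$ and is described by
\begin{equation}
\nu_\hbar=\sum_j\frac{c_j^2}{\omega_j^2}\,\delta_{\omega_j},\qquad K_\hbar(s)=\int\cos\omega s\;\nu_\hbar(d\omega).
\end{equation}
We assume that $0<\omega_j\le\omega_{\max}$, and that $\nu_\hbar$ converges weakly to a finite measure $\nu$ \emph{whose support is an infinite set}. The limiting friction kernel is $K$. Any increasingly fine discretization of a continuous spectral density with a cutoff and finite $K(0)>0$ qualifies, however quickly or slowly it is refined. No constant below depends on the number of oscillators.

For a phase point $z=(X_0,X_b)$, with $X_0=(R_0,P_0)$, put
\begin{equation}
|z|^2=R_0^2+P_0^2+\sum_j\big(\omega_jR_j^2+P_j^2/\omega_j\big).
\end{equation}
A \emph{packet} is a normalized Gaussian wave function with covariance at most $C\hbar$ in this norm, times an eigenvector $e_\sigma$ of $\sigma_z$, $\sigma=\pm1$. The coherent state $|z,\sigma\rangle$ is the packet centered at $z$ with covariance $\hbar/2$. Since $\sum_jc_j^2/\omega_j\le\omega_{\max}K_\hbar(0)$, the classical equations linearized about a path with bounded $R_0$ have a uniformly bounded generator. Evolution with the corresponding quadratic Hamiltonian therefore takes packets to packets.

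We consider uniformly bounded subsystem observables $\hat A$ that act on packets with $R_0\neq0$ as multiplication by $a(X_0,\sigma)$, up to $o(1)$. The function $a$ is real, bounded, and continuous for $R_0\ne0$. Examples are the species variable $\theta(\hat R_0)$ and the diabatic and adiabatic populations. We write $\hat A(t)=e^{i\hat Ht/\hbar}\hat Ae^{-i\hat Ht/\hbar}$.

The size of an operator $\hat B$ at a phase point is measured by $\|\hat B|z,\sigma\rangle\|^2$. Unlike an expectation value, this does not average away oscillating terms. It is a local mean square of the partial Wigner transform $B_W$, in the sense that $\sum_\sigma\int dz\,\|\hat B|z,\sigma\rangle\|^2=\int dX\,\mathrm{tr}\,B_W^\dagger B_W$.

\subsection{Surface-hopping process}

On the diabatic surface $\sigma$, elimination of the bath gives~\cite{Zwanzig}
\begin{align}
\ddot R_0&=-V'(R_0)-\sigma\gamma+\xi(s)-\int_0^sK_\hbar(s-u)\dot R_0(u)\,du,\label{gle}\\
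\xi(s)&=\sum_jc_j\Big[\Big(R_j-\frac{c_jR_0}{\omega_j^2}\Big)\cos\omega_js+\frac{P_j}{\omega_j}\sin\omega_js\Big],
\end{align}
where initial values appear in $\xi$. At each zero of $R_0$, let $\sigma$ be kept with probability
\begin{equation}
p=\exp\big(-\pi\delta^2/\gamma|P_0|\big),\label{lz}
\end{equation}
and reversed otherwise. Keeping $\sigma$ is a hop between adiabatic surfaces. This is the Landau--Zener form of surface hopping.~\cite{TP} It is an energy-conserving Markov process in the full phase space. Positive definiteness of the kernel keeps $R_0$ and $P_0$ bounded on $[0,t]$.

A \emph{branch} $w$ is a possible history on $[0,t]$. It has a path $R_w$, a probability $p_w$ and a final value $a_w$ of the observable. The mean and variance over branches are
\begin{equation}
\bar a=\sum_wp_wa_w,\qquad \mathcal V=\sum_wp_w(a_w-\bar a)^2.
\end{equation}
A \emph{return branch} $w'$ starts from the end of $w$ in the full phase space and runs back to time zero under the same rules. In reversed time it obeys Eq.~(\ref{gle}), with $\xi(s)$ replaced by $\xi(s)-\int_0^tK_\hbar(s-u)\dot R_w(u)du$. We write $w'=w$ for the one that retraces $w$.

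These definitions involve only the \emph{data} $(X_0,\sigma,\xi)$ and the kernel, so they also make sense with $K$ in place of $K_\hbar$. For \emph{thermal data}, $(X_0,\sigma)$ has the density
\begin{equation}
m(X_0,\sigma)=Z_s^{-1}e^{-\beta(P_0^2/2+V(R_0)+\sigma\gamma R_0)},
\end{equation}
and $\xi$ is an independent centered Gaussian process with covariance $K(s-u)/\beta$. Its $n$th derivative has variance $O(\omega_{\max}^{2n})$, so $\xi$ is almost surely an entire function. Under the classical Gibbs distribution, the finite-bath data converge in law to thermal data, with the uniform norm on $[0,t]$ for $\xi$. Indeed, the covariances converge and the variance of $\dot\xi$ is bounded.

Data are \emph{regular} if there are finitely many branches and return branches, and all zeros of $R_0$ on them are simple and lie in $(0,t)$. By continuous dependence on parameters, finite-bath data that converge to regular data eventually have the same set of branches, and the paths converge in $C^1$.

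\begin{lemma}\label{reg}
Thermal data are almost surely regular.
\end{lemma}

\emph{Proof.} (a) \emph{Zeros are simple.} We use the grid argument of Bulinskaya.~\cite{Bul} Fix a finite list of choices for a branch followed to time $s$, or for a whole branch and a return branch followed back to time $s$. For a finite bath, consider the initial points that realize this list with simple zeros. Their map to the final point is injective. It preserves energy and volume, since the two surfaces and the normal velocity agree at $R_0=0$. The Gibbs probability of realizing the list and ending in the box $0<|R_0|<x$, $|P_0|<y$ is thus at most $Cxy$. This event is open in $(X_0,\xi,K)$, so the bound passes to thermal data.

Suppose that the next zero is not simple. On a time grid of small spacing $h$, the branch lies at the preceding grid point in a box with $x=Lh^2$ and $y=Lh$, for some integer $L$ independent of $h$. Summing over the grid bounds the probability by $O(L^2h^2)$ for each $L$, so it is zero. Zeros at the ends of $[0,t]$ are excluded in the same way, using one grid point and $x=Lh$, $y=L$. There are only countably many lists.

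(b) \emph{Branches are finite in number.} Otherwise K\"onig's lemma gives a path $R$ with simple zeros $s_n\uparrow s_*$, and then $R,\dot R\to0$ at $s_*$. Return branches obey an equation of the same form with an entire force, so it suffices to consider a forward branch. Write $\ddot R=G(s)-\sigma\gamma$, where $\dot G$ is bounded, and put $v_n=|\dot R(s_n)|$. Over the excursion $[s_n,s_{n+1}]$,
\begin{equation}
v_{n+1}^2-v_n^2=-2\int\dot G\,R\,ds .
\end{equation}
Call an excursion a bounce if $|\ddot R|\ge c$ on it, for a fixed $c>0$. In a bounce $|R|\le v_n^2/2c$, so $v_{n+1}/v_n=1+O(s_{n+1}-s_n)$. The product of these factors converges to a nonzero limit. If $|G(s_*)|\neq\gamma$, every late excursion is a bounce, which contradicts $v_n\to0$.

By reflection we may now assume $G(s_*)=\gamma$. Put $\Gamma=\gamma-G$, $r=s_*-s$ and $\bar v(s)=\sup_{[s,s_*)}|\dot R|$. Late excursions with $\sigma=-1$ are bounces, and $\ddot R=-\Gamma$ on the others. Integrating backward from $s_*$ gives $\bar v\le C\int_s^{s_*}|\Gamma|$. Split $\Gamma=\Gamma_0+\Gamma_1$, with the analytic part
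\begin{equation}
\Gamma_0(s)=\gamma+V'(0)-\xi(s)+\int_0^{s_*}K(s-u)\dot R(u)\,du .
\end{equation}
Then $|\Gamma_1|\le Cr\bar v$ and $|\dot\Gamma_1|\le C\bar v$. Hence $\bar v\le C\int_s^{s_*}|\Gamma_0|$ for small $r$, and $\Gamma_0$ cannot vanish identically. Thus $\Gamma_0\sim kr^l$ with $k\ne0$ and $l\ge1$. It follows that $\bar v=O(r^{l+1})$, $\Gamma\sim kr^l$ and $\dot\Gamma\sim-klr^{l-1}$.

If $k<0$, then $R$ is strictly convex near $s_*$ and has at most two zeros there. If $k>0$, then $\Gamma$ is positive and decreasing. On excursions with $\sigma=+1$,
\begin{equation}
\frac{d}{ds}\Big(\frac{\dot R^2}{2\Gamma}+R\Big)=-\frac{\dot R^2\,\dot\Gamma}{2\Gamma^2}\ge0 .
\end{equation}
Together with the estimate for bounces, this keeps $v_n^2/\Gamma(s_n)$ bounded away from zero. But that ratio is $O(r^{l+2})$. Both cases are contradictory. $\square$

\subsection{Propagation through the crossings}

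In the rest of this section, $z=z_\hbar$ is a sequence of phase points whose data converge to regular data. For use in Sec.~\ref{disp} we include a continuous external force $\eta$. Let $U_\eta$ be the propagator of $\hat H-\eta(s)\hat R_0$ over $[0,t]$.

\begin{lemma}\label{pack}
There are packets $\phi_w$, centered at the ends of the branches and independent of $\eta$, such that
\begin{equation}
U_\eta|z,\sigma\rangle=\sum_w\sqrt{p_w}\;e^{\frac i\hbar\int_0^t\eta R_w\,ds}\,\phi_w+O\big(\hbar^{1/8}+\hbar^{-1/2}\|\eta\|_\infty\big).
\end{equation}
Likewise $U_\eta^\dagger\phi_w$ is a sum of packets $\phi_{ww'}$ over return branches, with the opposite sign of the phase.
\end{lemma}

\emph{Proof.} Surround each crossing time by a window of half-width $\tau=\hbar^{3/8}$. By Duhamel's formula, the error of an approximate solution is at most the time integral of the norm of its residual, divided by $\hbar$.

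\emph{Outside the windows.} Let $R(s)$ be the classical path and $q=\hat R_0-R(s)$. Let $H_\sigma$ be the diagonal element of $\hat H$. Let the Gaussian $\phi(s)$ evolve under $H_\sigma$ with $V$ expanded to second order about $R(s)$. Take
\begin{equation}
\psi=e^{i\vartheta}(\phi\,e_\sigma+\kappa\phi\,e_{-\sigma}),\qquad
\kappa=\frac{\sqrt\hbar\,\delta}{2\sigma\gamma R}\Big(1-\frac qR\Big),\qquad
\dot\vartheta=\frac{\eta R}{\hbar}-\frac{\delta^2}{2\sigma\gamma R}.
\end{equation}
Write $\varrho$ for $\eta q$ minus the Taylor remainder of $V$. Apart from the factor $e^{i\vartheta}$, the two components of $(i\hbar\partial_s-\hat H+\eta\hat R_0)\psi$ are
\begin{equation}
\Big[\varrho+\frac{\hbar\delta^2q}{2\sigma\gamma R^2}\Big]\phi,\qquad
\Big[[i\hbar\partial_s-H_\sigma,\kappa]+\kappa\Big(\varrho+\frac{\hbar\delta^2}{2\sigma\gamma R}\Big)-\frac{\sqrt\hbar\,\delta q^2}{R^2}\Big]\phi .
\end{equation}
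Both $q$ and $[i\hbar\partial_s-H_\sigma,q]/i\hbar=\hat P_0-\dot R$ are $O(\sqrt\hbar)$ on $\phi$. The residual divided by $\hbar$ is therefore $O(\sqrt\hbar/R^2+|\eta|/\sqrt\hbar)$. The zeros of $R$ are simple, so its integral is $O(\sqrt\hbar/\tau+\|\eta\|_\infty/\sqrt\hbar)$. Also $\|\kappa\phi\|=O(\sqrt\hbar/\tau)$.

\emph{Inside a window.} Let $u$ be the time from the crossing and $v$ the crossing velocity. Pass to the interaction picture of the quadratic Hamiltonian obtained by omitting the two-level terms and expanding $V$ about zero. There $\hat R_0(u)=\hat R_0+u\hat P_0+O(u^2)$. The last term is $u^2$ times a linear observable with bounded mean and fluctuations.

Consider states whose moments satisfy $\hat R_0=O(\sqrt\hbar)$ and $\hat P_0-v=O(\tau)$. On them the generator differs by $O(\tau^2+|\eta|\tau)$ from
\begin{equation}
H_{LZ}(u)=\gamma(vu+\hat R_0)\sigma_z+\sqrt\hbar\,\delta\,\sigma_x .
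\end{equation}
The propagator $U_{LZ}$ commutes with $\hat R_0$ and with the bath, and its $n$-fold commutator with $\hat P_0$ has norm $O(\tau^n)$. It therefore preserves these moment bounds, and using it costs $O(\tau^3/\hbar+\|\eta\|_\infty\tau^2/\hbar)$. The second term also bounds the omitted part of the phase $\hbar^{-1}\int\eta R_w$.

With $\delta=0$, the same estimate shows that the Gaussian on either surface at time $u$ is obtained from its value at the crossing by
\begin{equation}
Z(u)=\exp\big[-i\gamma\sigma_z(vu^2/2+\hat R_0u)/\hbar\big].
\end{equation}
Incoming and outgoing packets, both continued to $u=0$, are thus related by $Z(\tau)^{-1}U_{LZ}(\tau,-\tau)Z(-\tau)$.

This operator acts separately at each value $x$ of $\hat R_0$. The variable $y=(u+x/v)/\sqrt\hbar$ gives Zener's equation $i\,d\chi/dy=(\gamma vy\sigma_z+\delta\sigma_x)\chi$. Its propagator from $y_-<0$ to $y_+>0$ is known to be~\cite{Zener,HJ}
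\begin{equation}
D(y_+)\,S\,D(y_-)^{-1}+O\big(|y_+|^{-1}+|y_-|^{-1}\big),\qquad
D(y)=e^{-i\sigma_z\left(\gamma vy^2/2+\frac{\delta^2}{2\gamma v}\ln|y|\right)},
\end{equation}
locally uniformly in $v\neq0$. Here $S$ is unitary and $|S_{\sigma\sigma}|^2$ is given by Eq.~(\ref{lz}).

Insert $y_\pm=(\pm\tau+x/v)/\sqrt\hbar$ and use $\ln|y_\pm|=\ln(\tau/\sqrt\hbar)+O(x/\tau)$. The region $|x|>|v|\tau/2$ contributes $O(\sqrt\hbar/\tau)$ by Chebyshev's inequality. The factors $Z$ cancel. Up to a constant phase and an error $O(\sqrt\hbar/\tau)$, the passage $\sigma\to\sigma'$ multiplies the packet by
\begin{equation}
S_{\sigma'\sigma}\exp\big[i(\sigma-\sigma')\gamma\hat R_0^2/2v\hbar\big].
\end{equation}
The exponential leaves the center fixed and changes the covariance by a bounded shear, so the result is again a packet.

Finally, $\sqrt\hbar/\tau=\tau^3/\hbar=\hbar^{1/8}$, and only finitely many crossings occur. Backward evolution follows by time reversal, since $\hat H$ is real. $\square$

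\subsection{Off-diagonal contributions}

We next show that distinct branches cannot recombine. For a function $f$ on $[0,t]$, put $\tilde f(\omega)=\int_0^te^{i\omega s}f(s)ds$.

\begin{lemma}\label{rec}
Suppose that two histories share their bath coordinates at one end of $[0,t]$, and that the difference of their reaction coordinates converges uniformly to $f\not\equiv0$. Then the distance between their bath coordinates at the other end has a positive limit.
\end{lemma}

\emph{Proof.} The variable $\zeta_j=R_j+iP_j/\omega_j$ obeys $\dot\zeta_j=-i\omega_j\zeta_j+ic_jR_0/\omega_j$. The difference at the other end therefore has $|\Delta\zeta_j|=|c_j\tilde f(\omega_j)|/\omega_j$, with the finite-bath $f$. Hence
\begin{equation}
\sum_j\omega_j|\Delta\zeta_j|^2\to\int\omega|\tilde f|^2d\nu,\qquad
\frac12\sum_j\omega_j^2|\Delta\zeta_j|^2\to E_f\equiv\frac12\int\omega^2|\tilde f|^2d\nu .\label{Ef}
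\end{equation}
The nonzero entire function $\tilde f$ has finitely many zeros in $[0,\omega_{\max}]$, whereas the support of $\nu$ is infinite. Both limits are thus positive. $\square$

The bath coordinate along this difference has spread $O(\sqrt\hbar)$ in any packet. By Chebyshev's inequality, packets at the two centers are asymptotically orthogonal. So is the partial inner product, over the bath alone, of one packet with the bath coherent state at the other center. Distinct branches have distinct paths, because their accelerations differ by $2\gamma$ where they separate.

Now apply Lemma~\ref{pack}, then $\hat A$, and then Lemma~\ref{pack} backward. Set
\begin{equation}
f_{ww'}=R_{w'}-R_w,\qquad \psi_{ww'}=a_w\sqrt{p_wp_{w'}}\,\phi_{ww'},
\end{equation}
where $p_{w'}$ is the probability of the return branch.

The retraced terms can be identified by unitarity. The $\phi_w$ are asymptotically orthogonal, so $\langle z,\sigma|U_0^\dagger\phi_w\rangle=\sqrt{p_w}+o(1)$. In the expansion of $U_0^\dagger\phi_w$, only $\phi_{ww}$ overlaps $|z,\sigma\rangle$, and its coefficient is $\sqrt{p_w}$. Hence $\phi_{ww}=|z,\sigma\rangle+o(1)$. For $\|\eta\|_\infty=o(\sqrt\hbar)$ we obtain
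\begin{equation}
U_\eta^\dagger\hat AU_\eta|z,\sigma\rangle=\bar a\,|z,\sigma\rangle+\sum_w\sum_{w'\ne w}e^{-\frac i\hbar\int_0^t\eta f_{ww'}ds}\,\psi_{ww'}+o(1).\label{echo}
\end{equation}

Let $\Psi_f$ be the sum of those $\psi_{ww'}$ with $w'\ne w$ whose path difference has the limit $f$. There are finitely many such $f$, and none vanishes identically. By Lemma~\ref{rec}, the $\Psi_f$ are asymptotically orthogonal to each other and to $|z,\pm\rangle$. Since $\|\hat A(t)|z,\sigma\rangle\|^2\to\sum_wp_wa_w^2$, their weights $W_f=\|\Psi_f\|^2$ satisfy
\begin{equation}
\sum_fW_f\to\mathcal V .\label{sum}
\end{equation}
Thus the exact observable equals its surface-hopping value plus a remainder that is displaced in the bath. The total weight of the remainder is the variance over hopping histories.

\section{Reaction Rate and Quantum Sampling}\label{rate}

Let $\rho_b(R_0)$ be the bath state whose Wigner function is the quantum or the classical equilibrium distribution, conditional on the value $R_0$. Put $u_j=\beta\hbar\omega_j/2$. Each state is a Gaussian mixture of coherent states, with mean positions $c_jR_0/\omega_j^2$ and
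\begin{equation}
\beta\,\mathrm{Var}\,P_j=\beta\omega_j^2\,\mathrm{Var}\,R_j=
\begin{cases}u_j\coth u_j-u_j&\text{(quantum)},\\ 1-u_j&\text{(classical)}.\end{cases}\label{mix}
\end{equation}
The classical expression is positive for small $\hbar$. At fixed $X_0$, the bath averaged observable is the subsystem operator $\langle\hat A(t)\rangle_b=\Tr_b[\rho_b(R_0)\hat A(t)]$.

\begin{theorem}\label{full}
For quantum or classical sampling, for both values of $\sigma$ and almost every $X_0$,
\begin{equation}
\big\|\big(\langle\hat A(t)\rangle_b-\E_\xi\,\bar a\big)|X_0,\sigma\rangle\big\|\to0 ,
\end{equation}
where $\E_\xi$ is the average over the thermal force.
\end{theorem}

\emph{Proof.} Both expressions in Eq.~(\ref{mix}) tend to one uniformly in $j$. The force generated by the random center $X_b$ therefore converges in law to the thermal force. By Skorokhod's representation theorem we may take the convergence to be almost sure. For almost every $X_0$, Lemma~\ref{reg} and Fubini's theorem make the limit almost surely regular. Now
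\begin{equation}
\langle\hat A(t)\rangle_b|X_0,\sigma\rangle=\E\,\langle X_b|\hat A(t)|X_0,X_b,\sigma\rangle ,
\end{equation}
where the inner product is over the bath. Insert Eq.~(\ref{echo}) with $\eta=0$. The partial inner products $\langle X_b|\Psi_f\rangle$ vanish in the limit, by the remark after Lemma~\ref{rec}. The integrand has norm at most $\|\hat A\|$, so bounded convergence applies. $\square$

The norm includes both electronic components. The theorem therefore also shows that the bath averaged off-diagonal elements disappear.

For a reaction $A\rightleftharpoons B$, take $\hat N_A=\theta(-\hat R_0)$ and $\hat N_B=\theta(\hat R_0)$, and let $\rho=e^{-\beta\hat H}/Z$ be the equilibrium state of the whole coupled system. The symmetrized rate coefficient is $k_{AB}(t)=\dot C(t)/n_A^{eq}$, where $n_A^{eq}=\Tr\rho\hat N_A$ and
\begin{equation}
C(t)=\Tr\big[\rho^{1/2}\hat N_A\rho^{1/2}\hat N_B(t)\big].
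\end{equation}

\begin{theorem}\label{corr}
$C(t)$ converges to the probability that $R_0(0)<0$ and $R_0(t)>0$ in the hopping process with thermal data.
\end{theorem}

\emph{Proof.} We compare $\rho$ with
\begin{equation}
\rho'=\sum_\sigma\int dX_0\,m(X_0,\sigma)\,|X_0,\sigma\rangle\langle X_0,\sigma|\otimes\rho_b(R_0),
\end{equation}
using the quantum bath state. The energy $E_b$, entropy $S_b$ and partition function $Z_b$ of that state do not depend on $R_0$. With $E_s=P_0^2/2+V+\sigma\gamma R_0$, we have
\begin{align}
\Tr\rho'\hat H&=\sum_\sigma\int mE_s\,dX_0+E_b+O(\hbar),\\
-\Tr\rho'\ln\rho'&\ge S_b-\sum_\sigma\int m\ln(2\pi\hbar m)\,dX_0,\\
Z&\le e^{\beta\sqrt\hbar\,\delta}\,Z_bZ_s/2\pi\hbar .
\end{align}
The first line is a Gaussian integral. The second is the Berezin--Lieb inequality,~\cite{Lieb} obtained by applying Jensen's inequality for $-x\ln x$ in each eigenvector of $\rho'$. The third is the Golden--Thompson inequality $\Tr e^{X+Y}\le\Tr e^Xe^Y$ with $X=-\beta\hat P_0^2/2$, after $\sigma_x$ is bounded by its norm.

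The bath terms cancel in the relative entropy, leaving $\Tr\rho'(\ln\rho'-\ln\rho)=O(\sqrt\hbar)$. Pinsker's inequality then gives $\|\rho-\rho'\|_1=O(\hbar^{1/4})$.

The unitary operator $J=1-2\hat N_A$ acts on coherent states with $R_0\ne0$ as a sign, up to $o(1)$. Thus $\|\rho'-J\rho'J\|_1\to0$, and the same holds for $\rho$. The Powers--St{\o}rmer inequality~\cite{PS} gives
\begin{equation}
\|\rho^{1/2}-J\rho^{1/2}J\|_2^2\le\|\rho-J\rho J\|_1\to0 .
\end{equation}
Hence $C(t)=\Tr[\rho'\hat N_A\hat N_B(t)]+o(1)$. Theorem~\ref{full} and bounded convergence finish the proof. $\square$

The time-integrated quantum rate coefficient is therefore reproduced exactly in the limit, including all recrossings on both surfaces.

\section{Quantum Dispersion}\label{disp}

We now average only over a narrow distribution $g$ around a fixed bath point. Let $T_Y$ displace the bath by $Y$, and define $\langle\hat A(t)\rangle_g=\E[T_Y^\dagger\hat A(t)T_Y]$. Its Wigner transform is the convolution of $A_W(t)$ with $g$. The components of $Y$ are independent centered Gaussians with
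\begin{equation}
\mathrm{Var}\,Y_j^P=\omega_j^2\,\mathrm{Var}\,Y_j^R=\lambda^2k_\hbar(\omega_j)/\beta .
\end{equation}
Here $\lambda\to0$ is the width relative to the thermal width. The profile $k_\hbar\ge0$ converges uniformly to a continuous function $k$ that is positive for $\omega>0$.

The quantum dispersion is the Gaussian whose convolution with the classical bath distribution gives the quantum one.~\cite{GKK} It has $\lambda^2k_\hbar(\omega_j)=u_j\coth u_j-1$, and so corresponds to
\begin{equation}
\lambda=\hbar,\qquad k(\omega)=\beta^2\omega^2/12 .\label{qd}
\end{equation}

\begin{theorem}\label{thr}
Let the data of $z=z_\hbar$ converge to regular data, and let $\lambda/\hbar\to\Lambda\in[0,\infty]$. Then
\begin{equation}
\big\|\big(\langle\hat A(t)\rangle_g-\bar a\big)|z,\sigma\rangle\big\|^2=\sum_fW_f\,e^{-\Lambda^2Q_f}+o(1),\qquad
Q_f=\frac1\beta\int k\,|\tilde f|^2d\nu>0 .\label{main}
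\end{equation}
If $\mathcal V>0$, the error tends to zero if and only if $\Lambda=\infty$. Replacing $\bar a$ by any other number or $2\times2$ matrix does not lower the error asymptotically.
\end{theorem}

\emph{Proof.} In the interaction picture of the free bath, the displacement adds the force
\begin{equation}
\eta(s)=\sum_jc_j\big(Y_j^R\cos\omega_js+Y_j^P\omega_j^{-1}\sin\omega_js\big)
\end{equation}
to the reaction coordinate. Since $\hat A$ does not act on the bath, $T_Y^\dagger\hat A(t)T_Y=U_\eta^\dagger\hat AU_\eta$. Both $\eta$ and $\dot\eta$ have variance $O(\lambda^2)$, so $\E\|\eta\|_\infty^2=O(\lambda^2)$.

First suppose $\lambda\le\hbar^{3/4}$. Then $\|\eta\|_\infty=o(\sqrt\hbar)$ in probability, and Eq.~(\ref{echo}) may be averaged by bounded convergence. Each phase gives the Gaussian influence factor~\cite{FV}
\begin{equation}
\E\,e^{-\frac i\hbar\int\eta f_{ww'}ds}=\exp\Big(-\frac{\lambda^2}{2\beta\hbar^2}\int k_\hbar|\tilde f_{ww'}|^2d\nu_\hbar\Big)\to e^{-\Lambda^2Q_f/2}.
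\end{equation}
Here $Q_f>0$ by the argument of Lemma~\ref{rec}. Orthogonality of the $\Psi_f$ yields Eq.~(\ref{main}).

If $\lambda>\hbar^{3/4}$, write $Y=Y_1+Y_2$ with independent parts, where $Y_1$ has width $\hbar^{3/4}$. The force due to $Y_2$ tends to zero in probability, so the data of $z+Y_2$ have the same regular limit. Apply the first case at $z+Y_2$, with $\Lambda=\infty$, and average over $Y_2$. The error tends to zero, as claimed.

The criterion now follows from Eq.~(\ref{sum}), since there are finitely many $f$. The last assertion holds because the remainder is asymptotically orthogonal to $|z,\pm\rangle$. $\square$

For the quantum dispersion, Eqs.~(\ref{Ef}) and (\ref{qd}) give $\Lambda=1$ and $Q_f=\beta E_f/6$. Therefore
\begin{equation}
\big\|\big(\langle\hat A(t)\rangle_g-\bar a\big)|z,\sigma\rangle\big\|^2=\sum_fW_f\,e^{-\beta E_f/6}+o(1)\ \ge\ \mathcal V\,e^{-\beta\max_fE_f/6}-o(1).\label{nogo}
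\end{equation}

The condition $\mathcal V>0$ only says that the hops affect the observable. For $\hat A=\sigma_z$ it holds whenever the trajectory reaches the crossing before time $t$, because a deepest node of the branching tree has two outcomes with opposite $\sigma$. This event has positive probability for every $t>0$. By Lemma~\ref{reg} and Fatou's lemma, the mean square error over classically sampled initial points then stays bounded away from zero. This is so at every fixed positive temperature and for every bath considered here. No other choice of hopping rates can repair it, as long as the predicted observable varies on classical scales.

The formula is explicit when there is one crossing, at time $s_1$, and no branch or return branch meets another. There is then a single $f$, and the error tends to
\begin{equation}
p(1-p)(a_+-a_-)^2\,e^{-\beta E_f/6},
\end{equation}
where $a_\pm$ are the two outcomes. For small $s_1$ we have $|f(s)|\simeq\gamma(s_1-s)^2$ on $[0,s_1]$, so that
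\begin{equation}
\frac{\beta E_f}{6}\simeq\frac{\beta\gamma^2s_1^6}{108}\int\omega^2d\nu .
\end{equation}
The time scale of this damping does not shrink with $\hbar$. This is consistent with the persistent oscillations found numerically in Ref.~\onlinecite{GKK}.

Theorem~\ref{thr} also shows how little averaging is needed. The zero-point spread has $\lambda$ of order $\sqrt\hbar$, far above the threshold. The quantum dispersion is much narrower than the zero-point spread, and it is only comparable to the wavelength of the interference fringes in phase space.

\section{Conclusion}\label{conc}

For the reaction model of Ref.~\onlinecite{GKK}, Markovian surface hopping is an exact semiclassical limit of bath averaged quantum dynamics. This holds for quantum and classical sampling, for any number of recrossings, and for the equilibrium correlation function. The mechanism is that different hopping histories always leave different records in a bath with infinitely many frequencies.

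An average removes the resulting coherences precisely when its width is large compared with $\hbar$. The failure of the quantum dispersion average is therefore not an accident of particular parameters. In this limit it occurs whenever the hops affect the observable, and Eq.~(\ref{nogo}) gives its size. The failure concerns the observable at a fixed phase point, which is what a master equation in the full phase space must describe. It disappears once the rest of the thermal average is taken.

The results are asymptotic and hold at fixed time. We have not obtained an overall convergence rate or uniformity as $t\to\infty$. The hopping probabilities that emerge are those of Landau and Zener, and we make no claim about the memory-kernel rates of Refs.~\onlinecite{GK} and \onlinecite{GKK} at finite $\hbar$. For harmonic $V$, quantum-classical Liouville dynamics is exact,~\cite{MCK} so the theorems apply to it directly. For anharmonic $V$ they concern the exact quantum dynamics that it approximates.

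\begin{thebibliography}{99}
\bibitem{TP} J. C. Tully and R. K. Preston, J. Chem. Phys. \textbf{55}, 562 (1971).
\bibitem{Tully} J. C. Tully, J. Chem. Phys. \textbf{93}, 1061 (1990).
\bibitem{FW} H. Frauenfelder and P. G. Wolynes, Science \textbf{229}, 337 (1985).
\bibitem{CW} R. E. Cline and P. G. Wolynes, J. Chem. Phys. \textbf{86}, 3836 (1987).
\bibitem{KC} R. Kapral and G. Ciccotti, J. Chem. Phys. \textbf{110}, 8919 (1999).
\bibitem{GK} R. Grunwald and R. Kapral, J. Chem. Phys. \textbf{126}, 114109 (2007).
\bibitem{GKK} R. Grunwald, H. Kim, and R. Kapral, J. Chem. Phys. \textbf{128}, 164110 (2008); arXiv:0801.3406.
\bibitem{RK} J. P. Rank and R. Kapral, J. Chem. Phys. \textbf{132}, 074106 (2010).
\bibitem{SOL} J. E. Subotnik, W. Ouyang, and B. R. Landry, J. Chem. Phys. \textbf{139}, 214107 (2013).
\bibitem{Kapral} R. Kapral, Chem. Phys. \textbf{481}, 77 (2016).
\bibitem{GN} M. Galperin and A. Nitzan, arXiv:2609.07272 (2026).
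\bibitem{SS} J. E. Subotnik and N. Shenvi, J. Chem. Phys. \textbf{134}, 244114 (2011).
\bibitem{HJ} G. A. Hagedorn and A. Joye, Ann. Inst. H. Poincar\'e A \textbf{68}, 85 (1998); Rev. Math. Phys. \textbf{11}, 41 (1999).
\bibitem{FL} C. Fermanian Kammerer and C. Lasser, Commun. Math. Phys. \textbf{353}, 1011 (2017); arXiv:1605.03520.
\bibitem{JSS} D. Jakobson, Y. Safarov, and A. Strohmaier, Amer. J. Math. \textbf{137}, 859 (2015).
\bibitem{LZ} J. Lu and Z. Zhou, Math. Comp. \textbf{87}, 2189 (2018); arXiv:1602.06459.
\bibitem{Halliwell} J. J. Halliwell, Phys. Rev. D \textbf{60}, 105031 (1999).
\bibitem{Zwanzig} R. Zwanzig, J. Stat. Phys. \textbf{9}, 215 (1973).
\bibitem{Bul} E. V. Bulinskaya, Theory Probab. Appl. \textbf{6}, 435 (1961).
\bibitem{Zener} C. Zener, Proc. R. Soc. London A \textbf{137}, 696 (1932).
\bibitem{Lieb} E. H. Lieb, Commun. Math. Phys. \textbf{31}, 327 (1973).
\bibitem{PS} R. T. Powers and E. St{\o}rmer, Commun. Math. Phys. \textbf{16}, 1 (1970).
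\bibitem{FV} R. P. Feynman and F. L. Vernon, Ann. Phys. (N.Y.) \textbf{24}, 118 (1963).
\bibitem{MCK} D. Mac Kernan, G. Ciccotti, and R. Kapral, J. Chem. Phys. \textbf{116}, 2346 (2002).
\end{thebibliography}

\end{document}
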